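\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bp}{\mathbf{p}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
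\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Unbounded orbits in smooth outer billiards]{Unbounded orbits in $C^3$-generic outer billiards and in $C^\infty$ outer billiards with a flat point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $2\le r<7/2$, the outer billiard about a $C^r$-generic convex curve of positive curvature has orbits escaping to infinity. No symmetry is required. The same conclusion holds for generic $C^\infty$ perturbations of the support function of any strictly convex $C^\infty$ curve with an infinitely flat point. In particular, the question of Moser and Neumann has a positive answer for $C^3$ tables of positive curvature, and for $C^\infty$ tables whose curvature vanishes at a single point. This strengthens a recent theorem of Sorrentino on centrally symmetric $C^1$ tables with purely singular curvature. The proof adds a random series of bumps to the support function. Almost surely, the dynamics on any surviving invariant curve is bi-H\"older conjugate to a Diophantine rotation, which an infinitely flat point forbids. For positive curvature, a finer estimate shows that the conjugacy can have no correlation dimension.
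\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K\subset\R^2$ be a compact strictly convex body, the \emph{table}. From a point $x\notin K$, follow the tangent ray that leaves $K$ on its left, and stop after twice the distance to the contact point. This defines the \emph{outer billiard map} $T$, an area-preserving homeomorphism of $\R^2\setminus K$. The system goes back to Neumann \cite{Neu59}. Moser \cite{Mos73,Mos78} proposed it as a test case for stability problems, and made the following question widely known.

\medskip
\noindent{\bf Question (Moser, Neumann):} \emph{Can an outer billiard orbit be unbounded?}
\medskip

The answer is no if $\partial K$ is $C^6$ and has positive curvature: by the work of Moser and R.~Douady \cite{Mos73,Dou82}, there are then invariant curves arbitrarily far from the table. The first tables with unbounded orbits had corners. They are the Penrose kite of Schwartz \cite{Sch07} and the half-disk of Dolgopyat and Fayad \cite{DF09}. For strictly convex tables, Boyland \cite{Boy96} gave conditions that exclude invariant curves near the table, and singled out their existence near infinity as a main open problem.

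The work closest to ours is that of Sorrentino \cite{Sor26}. He proves that a $C^1$-generic centrally symmetric, strictly convex table with $C^1$ boundary has escaping orbits. His argument rests on a rigidity theorem which uses the symmetry and requires the radius of curvature to be a purely singular measure. Hence it cannot produce a $C^2$ table. In this paper we remove the symmetry assumption and pass to tables with continuous curvature.

\medskip
\noindent{\bf Main Theorem (informal statement).} \emph{Escaping orbits exist for a typical $C^3$ table of positive curvature, and for a typical $C^\infty$ strictly convex table with an infinitely flat point.}

\subsection{Spaces of tables}\label{sec:spaces}
Put $\bn(\theta)=(\cos\theta,\sin\theta)$ and $\bt(\theta)=(-\sin\theta,\cos\theta)$. We identify a table with its support function $h(\theta)=\max_{x\in K}x\cdot\bn(\theta)$. Let $P\in\{\pi,2\pi\}$ and $\T=\R/P\Z$. The choice $P=2\pi$ covers all tables, and $P=\pi$ the centrally symmetric ones. We use three kinds of spaces.
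\begin{itemize}
\item $\cH^1$ is the set of $P$-periodic support functions of strictly convex bodies with regular $C^1$ boundary, with the $C^1$ topology. Equivalently, $h\in C^1(\T)$ and $h+h''$ is a positive measure of full support.
\item For real $r\ge2$, $\cH^r=\{h\in C^r(\T):h+h''>0\}$ with the $C^r$ topology, where $C^r$ is the H\"older space if $r\notin\Z$. These are the tables with $C^r$ boundary and positive curvature.
\item Let $h_*\in\cH^1$ have a $C^\infty$ boundary whose curvature $k_*$ vanishes to infinite order at some point (an \emph{infinitely flat point}). We put
\[
\cH^\infty(h_*)=\bigl\{h_*+V:\ V\in C^\infty(\T),\ \|V+V''\|_\infty<1/\max k_*\bigr\},
\]
with the $C^\infty$ topology on $V$.
\end{itemize}
All tables in $\cH^\infty(h_*)$ are strictly convex with $C^\infty$ boundary. Indeed, the normal angle $\theta$ is a smooth function of arclength on the boundary of $h_*$, and adding $V$ moves each boundary point by $V(\theta)\bn(\theta)+V'(\theta)\bt(\theta)$. The new curve has speed $1+k_*(V+V'')>0$ and curvature $k_*/(1+k_*(V+V''))$. In particular no new zero of the curvature appears.

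\subsection{Main Theorem}

\begin{mainthm}
Let $P\in\{\pi,2\pi\}$, and let $\cX$ be one of the following spaces:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $\cH^r$, with $r=1$ or $2\le r<7/2$;
\item $\cH^\infty(h_*)$, with $h_*$ as above.
\end{enumerate}
There is a dense $G_\delta$ set $\cR\subset\cX$ such that, for every $h\in\cR$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $T$ has no invariant graph \textup{(}Definition~\textup{\ref{def:graph})};
\item some $x\in\R^2\setminus K$ satisfies $|T^nx|\to\infty$ as $n\to+\infty$.
\end{enumerate}
\end{mainthm}

\begin{remark}
{\bf (i)} The case $r=1$, $P=\pi$ is the dynamical part of the main theorem of \cite{Sor26}. The case $r=1$, $P=2\pi$ shows that a Baire-typical convex body has escaping orbits. Indeed, $\cH^1$ is then residual among convex bodies \cite{Kle59}, and its topology is that of the Hausdorff metric.

{\bf (ii)} By flattening a short arc of a circle one obtains an $h_*$ whose curvature has exactly one zero. Thus (B) shows that the theorem of Moser and Douady fails, even for $C^\infty$ tables, once the curvature may vanish at one point. For inner billiards a flat point excludes all invariant curves \cite{Mat82}. For outer billiards no local condition on the curvature can do so \cite[Section 4]{Boy96}, which is why a perturbation is needed.

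{\bf (iii)} Herman \cite{Her83} destroyed all invariant curves of an integrable twist map by perturbations of the generating function that are small in $C^{3-\varepsilon}$; see also \cite{Wan14}. Here the generating function is as smooth as $h$. So (A) goes beyond that exponent, and it starts from an arbitrary table.

{\bf (iv)} We prove nothing about positively curved tables with $r\ge7/2$, or about analytic tables with flat points.
\end{remark}

\subsection{Strategy of the proof}
We add to the support function independent random bumps of width about $1/N$ and height about $N^{-\gamma}$, at all dyadic scales $N$.

\medskip
\noindent{\bf $\bullet$ Step 1 (Almost minimizers are rare).} An invariant graph provides many configurations of almost minimal action. We show that $\kappa$ almost minimizers which respond independently to the bumps coexist only with probability $O(N^{-c\kappa})$. Since $\kappa$ is arbitrary, a union bound treats all rotation numbers at once.

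\medskip
\noindent{\bf $\bullet$ Step 2 (Regularity of invariant graphs).} For every $\gamma$, Step 1 forces the dynamics on any invariant graph to be bi-H\"older conjugate to a Diophantine rotation. Then $h'$ is H\"older continuous, which is false at an infinitely flat point.

\medskip
\noindent{\bf $\bullet$ Step 3 (Positive curvature).} For $\gamma<7/2$ we let many bumps, placed along an orbit, act together. This gives an inequality between two scales of the conjugacy, which no value of its correlation dimension can satisfy.

\medskip
\noindent{\bf $\bullet$ Step 4 (Escaping orbits).} We deduce (ii) from (i) as in \cite{Sor26}, using Le Calvez's topological version \cite{LC23} of Mather's connecting theorem \cite{Mat91}.

\medskip
Destroying one invariant curve by a bump placed in a gap of a minimizing orbit is an idea of Mather \cite{Mat88}; see also Forni \cite{For94}. Step 1 is a quantitative relative of the convexity argument of Bernard and Contreras \cite{BC08}. Union bounds over grids of initial conditions appear in the work of Kaloshin and Hunt \cite{KH07}. Besides Step 4, we take from \cite{Sor26} the form of the generating function and the symmetrization of invariant graphs.

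\subsection{Organization of the article}
Section~\ref{sec:prelim} describes the map and its action; the routine proofs are in Appendix~\ref{app}. Steps 1 to 4 occupy Sections~\ref{sec:random} to~\ref{sec:escape}, in this order.

\section{Setting and background}\label{sec:prelim}

\subsection{The outer billiard map}
Let $h\in\cH^1$. The supporting line with normal $\bn(\theta)$ touches $K$ at $\bp(\theta)=h(\theta)\bn(\theta)+h'(\theta)\bt(\theta)$. If $d=\eta-\theta\in(0,\pi)$, the supporting lines with normals $\bn(\theta)$ and $\bn(\eta)$ meet at
\[
X(\theta,\eta)=\bp(\theta)+s^+(\theta,\eta)\,\bt(\theta)=\bp(\eta)-s^-(\theta,\eta)\,\bt(\eta),
\]
where the tangent lengths $s^\pm>0$ are
\begin{equation}\label{eq:s}
s^+=\frac{h(\eta)-h(\theta)\cos d}{\sin d}-h'(\theta),\qquad
s^-=\frac{h(\theta)-h(\eta)\cos d}{\sin d}+h'(\eta).
\end{equation}
Uniformly in $\theta$, they tend to $0$ as $d\to0$. As $d\to\pi$, $s^\pm\sin d$ tends uniformly to the width $h(\theta)+h(\theta+\pi)>0$. Differentiating gives the twist relations
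\begin{equation}\label{eq:twist}
\partial_\eta s^+=\frac{s^-}{\sin d}>0,\qquad \partial_\theta s^-=-\frac{s^+}{\sin d}<0.
\end{equation}
The pairs $(\theta,\eta)$, modulo $(2\pi,2\pi)$, are continuous coordinates on $\R^2\setminus K$. In them $T$ lifts to
\begin{equation}\label{eq:F}
F(\theta,\eta)=(\eta,\zeta),\qquad\text{where}\quad s^+(\eta,\zeta)=s^-(\theta,\eta).
\end{equation}
A sequence $(\theta_i)$ with $F(\theta_{i-1},\theta_i)=(\theta_i,\theta_{i+1})$ will also be called an orbit.

\begin{definition}\label{def:graph}
An \emph{invariant graph} is a curve $\Gamma=\{\bp(\theta)+s(\theta)\bt(\theta)\}$ with $T(\Gamma)=\Gamma$, where $s$ is continuous, positive and $2\pi$-periodic.

For $\delta>0$, let $\cG_\delta(h)$ be the set of increasing homeomorphisms $g$ of $\R$ such that $g(\theta+P)=g(\theta)+P$, $2\delta\le g-\id\le\pi-2\delta$, and
\begin{equation}\label{eq:g}
s^+(\theta,g\theta)=s^-(g^{-1}\theta,\theta)\qquad\text{for all }\theta.
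\end{equation}
Put $\cF_\delta=\{h\in\cH^1:\cG_\delta(h)\neq\emptyset\}$.
\end{definition}

\begin{lemma}\label{lem:closed}
A table $h\in\cH^1$ has an invariant graph if and only if $h\in\cF_\delta$ for some $\delta>0$. Each $\cF_\delta$ is closed in $\cH^1$.
\end{lemma}

\subsection{Configurations and their action}
Fix $\delta>0$. A pair $(\theta,\eta)$ is \emph{admissible} if $\delta\le\eta-\theta\le\pi-\delta$. A \emph{configuration} is a finite sequence $z=(z_0,\dots,z_n)$ whose consecutive pairs are admissible. Its \emph{action} is
\[
A_h(z)=\sum_{i=0}^{n-1}L(z_i,z_{i+1}),\qquad
L(\theta,\eta)=\frac{2h(\theta)h(\eta)-(h(\theta)^2+h(\eta)^2)\cos d}{2\sin d}.
\]
A direct computation gives
\begin{equation}\label{eq:dL}
2\partial_1L=h'(\theta)^2-h(\theta)^2-(s^+)^2,\quad
2\partial_2L=h(\eta)^2-h'(\eta)^2+(s^-)^2,\quad
\partial_{12}L=-\frac{s^+s^-}{\sin d}.
\end{equation}
Thus orbits are the critical points of the action with fixed endpoints.

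A \emph{class} is the set of all configurations with prescribed $n,z_0,z_n$ (a \emph{pinned class}), or the set of all configurations with $n=q$ and $z_q=z_0+pP$ (the \emph{periodic class} $(p,q)$). A configuration is \emph{$\epsilon$-minimal} in a class if its action exceeds the minimum over the class by at most $\epsilon$.

By \eqref{eq:s}, the derivative of $L$ with respect to $h$ in a direction $V$ is $V(\theta)(s^++h'(\theta))+V(\eta)(s^--h'(\eta))$. Hence, if $z$ is periodic or $V(z_0)=V(z_n)=0$, the derivative of the action is
\begin{equation}\label{eq:var}
\dot A_h(z)V=\sum_i\bigl(s^-(z_{i-1},z_i)+s^+(z_i,z_{i+1})\bigr)V(z_i),
\end{equation}
summed over one period or over $0<i<n$ respectively.

The next lemma is a quantitative form of the classical fact that orbits on invariant graphs minimize the action.

\begin{lemma}\label{lem:W}
Let $g\in\cG_\delta(h)$. There is a function $W$ on admissible pairs with the following properties, where $W(z):=\sum_iW(z_i,z_{i+1})$.
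\begin{enumerate}[label=\textup{(\alph*)}]
\item $0\le W(\theta,\eta)\le C\,|\eta-g\theta|\,|\theta-g^{-1}\eta|$.
\item $A_h(z)-W(z)$ is constant on each class. In particular $z$ is $W(z)$-minimal in any class containing it.
\item If $h\in C^2$, then $W(\theta,\eta)\le C|\eta-g\theta|^2$.
\end{enumerate}
The constants depend only on $h$ and $\delta$.
\end{lemma}

\section{Random tables}\label{sec:random}

\subsection{The random perturbation}\label{sec:model}
Fix $\gamma>3$ and $h_0\in\cH^1$ such that, as measures, $h_0+h_0''\ge c_0\dd\theta$ for some $c_0>0$.

Let $\psi=\mathbf 1_{[-1/2,1/2]}*\chi$, where $\chi\ge0$ is smooth, has integral $1$, and is positive exactly on $(-3/2,3/2)$. Then $\psi\ge0$ is supported in $[-2,2]$, $\psi(0)>0$, and $\psi'>0$ on $(-2,-1]$. Moreover
\begin{equation}\label{eq:psi}
\sum_{j\in\Z}\psi(x-j)=1,\qquad \inf_x\max_{j\in\Z}|\psi'(x-j)|>0.
\end{equation}
For a power of two $N$ and $j\in\Z/N\Z$, the \emph{bump} $\psi_{N,j}$ is the $P$-periodization of $\psi(N\theta/P-j)$. Its \emph{centre} is $jP/N$. The \emph{random table} is
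\begin{equation}\label{eq:random}
h=h_0+\sum_{N\ge N_0}N^{-\gamma}\sum_j\xi_{N,j}\,\psi_{N,j},
\end{equation}
where $N$ runs over powers of two and the $\xi_{N,j}$ are independent standard Gaussian variables, each conditioned on $|\xi_{N,j}|\le\log N$. For every outcome,
\begin{equation}\label{eq:small}
\|h-h_0\|_{C^r}\le C_r\sum_{N\ge N_0}N^{r-\gamma}\log N\qquad(r<\gamma).
\end{equation}
We take $N_0$ so large that $h+h''\ge\frac12c_0\dd\theta$ for all outcomes, and that at each level $N\ge N_0$ the $N$ conditions $|\xi_{N,j}|\le\log N$ have joint Gaussian probability at least $1/2$.

The possible tables form a compact subset of $\cH^1$. So, with $\delta$ fixed, $s^\pm$ and the weights in \eqref{eq:var} lie between two positive constants that do not depend on the outcome.

\subsection{Almost minimizers are rare}
Let $\kappa\ge1$ be an integer.

\begin{definition}\label{def:test}
A \emph{test} at level $N$ consists of a class $\cZ$, numbers $R\ge1$ and $b,\epsilon>0$, and functions
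\[
V_l=\sum_jv_{l,j}\psi_{N,j},\qquad 0\le v_{l,j}\le1,\qquad 1\le l\le\kappa.
\]
The vectors $v_l$ must have disjoint supports, each with at most $R$ elements; we say that the test \emph{uses} the corresponding bumps. If $\cZ$ is pinned, the $V_l$ must vanish at its endpoints. The \emph{weight} of the test is
\[
w=N^\gamma R^{3/2}\epsilon/b^2.
\]
A table $h$ \emph{fails} the test if there are $\epsilon$-minimal $z^0,\dots,z^\kappa\in\cZ$ such that:
\begin{itemize}
\item for each $k$, at most $R$ indices $0\le i<n$ satisfy $\sum_lV_l(z^k_i)\ne0$;
\item the numbers $m_{kl}=\dot A_h(z^k)V_l-\dot A_h(z^0)V_l$ satisfy $|m_{kk}|-\sum_{l\ne k}|m_{kl}|\ge b$ for $1\le k\le\kappa$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:test}
The random table fails a test of weight $w$ with probability at most $C_\kappa w^\kappa$. The same bound holds conditionally on the coefficients of all bumps not used by the test. Here $C_\kappa$ does not depend on the test.
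\end{lemma}

\begin{proof}
We may assume that all $v_l\ne0$ and that $b\le CR$, since otherwise no table fails. The used coefficients have a joint density at most twice the standard Gaussian one. Decompose a standard Gaussian vector along the orthogonal vectors $v_l$ and their orthogonal complement, and fix the last component. The table becomes
\[
h_x=h^\perp+\sum_lx_lV_l,
\]
where the $x_l$ are independent Gaussian variables with densities at most $N^\gamma R^{1/2}$. The suprema of their joint density over the unit lattice cubes add up to at most $(3N^\gamma R^{1/2})^\kappa$. Let $\Omega$ be the set of $x$ in one such cube for which $h_x$ is a possible table and fails the test. It suffices to prove
\begin{equation}\label{eq:Omega}
|\Omega|\le C_\kappa(R\epsilon/b^2)^\kappa.
\end{equation}

Let $z$ satisfy the first condition in the definition of failure. Then $x\mapsto A_{h_x}(z)$ is a quadratic polynomial in which at most $2R$ terms $L(z_i,z_{i+1})$ depend on $x$. So $a_z(x)=A_{h_x}(z)-C_1R|x|^2$ is concave for a suitable constant $C_1$.

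For $x\in\Omega$ choose $z^0,\dots,z^\kappa$ witnessing failure, and let $\Sigma(x)$ be the simplex with vertices $\nabla a_{z^k}(x)$. Its edges from the vertex $k=0$ are the rows of $(m_{kl})$. By diagonal dominance this matrix has least singular value at least $b/\sqrt\kappa$. Thus $\Sigma(x)$ contains a closed ball of radius $c_\kappa b$, with centre $y(x)$ say. By \eqref{eq:var}, the centres $y(x)$, $x\in\Omega$, lie in a set of diameter $C_\kappa R$.

Let $z$ and $z'$ be witnesses for $x$ and $x'$ respectively. Minimality and concavity give
\[
a_z(x)\le a_{z'}(x)+\epsilon\le a_{z'}(x')+\nabla a_{z'}(x')\cdot(x-x')+\epsilon.
\]
Adding the symmetric inequality and taking convex combinations, we get
\[
(y-y')\cdot(x-x')\le2\epsilon\qquad\text{for all }y\in\Sigma(x),\ y'\in\Sigma(x').
\]
Suppose $x\neq x'$ and $|y(x)-y(x')|\le c_\kappa b$. Take $y=y(x)+c_\kappa be$ and $y'=y(x')-c_\kappa be$, where $e=(x-x')/|x-x'|$. This yields $|x-x'|\le2\epsilon/(c_\kappa b)$. Hence $\Omega$ is covered by $C_\kappa(R/b)^\kappa$ sets of that diameter, and \eqref{eq:Omega} follows.
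\end{proof}

We shall also need tests that depend on some orbits of the random table.

\begin{lemma}\label{lem:adaptive}
Fix $N$, a length $m$ and finitely many initial pairs, and consider the orbit segments $(\theta_0,\dots,\theta_m)$ of the random table issued from these pairs. Suppose that a measurable rule assigns to these segments either nothing, or a test at level $N$ of weight at most $w$ such that no used bump has a point of the segments in its support. Then the probability that a test is assigned and is failed is at most $C_\kappa w^\kappa$.
\end{lemma}

\begin{proof}
Condition on all levels other than $N$, and write $\xi=(\xi_{N,j})_j$. Let $\cV(\xi)$ be the set of $j$ such that the support of $\psi_{N,j}$ contains a point of the segments. If $\xi'$ agrees with $\xi$ on $\cV(\xi)$, the two tables have the same values of $h$ and $h'$ at all these points. By \eqref{eq:s} and \eqref{eq:F}, they have the same segments. Thus, for each set $\cV$, the event $\{\cV(\xi)=\cV\}$ and the test assigned on it depend only on $(\xi_j)_{j\in\cV}$. That test uses no bump from $\cV$. Apply the conditional form of Lemma~\ref{lem:test} and sum over $\cV$.
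\end{proof}

\section{Regularity Theorem}\label{sec:regularity}

We keep the setting of Section~\ref{sec:model}, fix $\delta>0$, and put $a=\gamma+1$ and $B=a^3$. From now on the constants $C,c$, and the meaning of ``large'', may depend on the outcome and on $g$. Exponents never do. We write $\|x\|$ for the distance from $x$ to $\Z$.

\begin{theorem}[{\bf Regularity Theorem}]\label{thm:regularity}
Almost surely, every $g\in\cG_\delta(h)$ has the following properties. There are an irrational $\omega\in(0,1)$ and an increasing homeomorphism $\phi$ of $\R$ with
\[
\phi(0)=0,\qquad\phi(t+1)=\phi(t)+P,\qquad g(\phi(t))=\phi(t+\omega).
\]
Moreover $\|i\omega\|\ge c\,i^{-B}$ for all $i\ge1$, and
\begin{equation}\label{eq:holder}
c\,|I|^B\le|\phi(I)|\le C\,|I|^{1/B}\qquad\text{for all intervals $I$ with }|I|\le1.
\end{equation}
\end{theorem}

The proof rests on the fact that the orbit of an interval can neither be very thin at both ends nor close up very well.

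\begin{lemma}\label{lem:neck}
Almost surely there is $\ell_0>0$ such that no $g\in\cG_\delta(h)$ and no interval $J$ of length $0<\ell\le\ell_0$ satisfy either of the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For some $1\le m,n\le\ell^{-a-1}$, the intervals $g^iJ$ with $-m\le i\le n$, $i\ne0$, are disjoint from $J$ in $\T$, and $|g^{-m}J|,|g^nJ|\le\ell^a$.
\item For some integers $p$ and $1\le q\le\ell^{-a-1}$, the intervals $g^iJ$ with $0<i<q$ are disjoint from $J$ in $\T$, and $|g^q\theta-\theta-pP|\le\ell^a$ on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) or (b) holds with $\ell$ small. We may assume that $J$ meets $[0,P]$. Let $N$ be the least power of two with $N\ell\ge100\kappa P$. Choose $j$ so that the bumps $\psi_{N,j+5k}$, $0\le k\le\kappa$, are supported in the middle third of $J$. Put $V_k=\psi_{N,j+5k}$ for $k\ge1$. Let $z^k$ be the $g$-orbit of the centre of $\psi_{N,j+5k}$ in $J$, over the times $-m,\dots,n$ in case (a) and $0,\dots,q$ in case (b).

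In case (a), move the first points of all $z^k$ to one point of $N^{-a}\Z$, and do the same with the last points. Displacements of at most $2\ell^a$ suffice, and the $V_l$ vanish at the new endpoints. In case (b), replace $z^k_q$ by $z^k_0+pP$. In both cases the $z^k$ now belong to a single class. By Lemma~\ref{lem:W}(a), $W(z^k)\le C\ell^a\le N^{1/2-a}$.

By disjointness and \eqref{eq:var}, the matrix $(m_{kl})$ is diagonal, with diagonal entries at least a nonrandom constant $b>0$. So $h$ fails a test with $R=1$ and $\epsilon=N^{1/2-a}$, whose weight is $b^{-2}N^{-1/2}$. This test is determined by $j$ and by the class. For large $N$ there are at most $N^{C(\gamma)}$ possibilities, with $C(\gamma)$ independent of $\kappa$. Take $\kappa>2C(\gamma)$. By Lemma~\ref{lem:test} and the Borel--Cantelli lemma, almost surely only finitely many of these tests are failed.
\end{proof}

We recall some facts on continued fractions. Let $p/q$ and $p'/q'$ be consecutive convergents of an irrational $\omega$, with $q$ large. Then
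\begin{equation}\label{eq:cf}
\frac1{2q'}<|q\omega-p|<\frac1{q'},\qquad\|i\omega\|\ge|q\omega-p|\quad(0<i<q').
\end{equation}
In particular $\|i\omega\|>1/(2q)$ for $0<i<q$, and the points $i\omega$, $0\le i<q$, cut $\R/\Z$ into arcs shorter than $2/q$.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:regularity}}]
We first claim that for large $n$,
\begin{equation}\label{eq:wander}
g^iJ\cap J=\emptyset\ \text{ in $\T$ for }0<i\le n\quad\Longrightarrow\quad|J|\le(P/n)^{1/a}.
\end{equation}
Otherwise shrink $J$ to length $\ell=(P/n)^{1/a}$. The intervals $gJ,\dots,g^nJ$ are pairwise disjoint, so one of them has length at most $P/n=\ell^a$. The same is true of $g^{-1}J,\dots,g^{-n}J$. This contradicts Lemma~\ref{lem:neck}(a).

So $g$ has no wandering interval. If its rotation number were $p/q$ in lowest terms, this would force $g^q=\id+pP$, and every short interval would satisfy Lemma~\ref{lem:neck}(b). Hence the rotation number $\omega$ is irrational, and Poincar\'e's classification provides the conjugacy $\phi$.

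Let $q<q'$ be large consecutive denominators of $\omega$. Some interval $I_q$ of length $1/(2q)$ has $|\phi(I_q)|\ge P/(2q)$. Choose $J_q\subset\phi(I_q)$ of length $1/q$. It is disjoint from $g^iJ_q$ for $0<|i|<q$.

By \eqref{eq:cf}, the open interval between $\theta$ and $g^q\theta-pP$ is disjoint from its first $q'-1$ iterates. By \eqref{eq:wander} its length is at most $Cq'^{-1/a}$, for every $\theta$. Lemma~\ref{lem:neck}(b), applied to $J_q$, gives $Cq'^{-1/a}>q^{-a}$. Thus
\begin{equation}\label{eq:dio}
q'\le Cq^{a^2},
\end{equation}
and \eqref{eq:cf} yields $\|i\omega\|\ge c\,i^{-a^2}$.

Now let $I$ be a short interval. If $q$ is the largest denominator with $|I|\le1/(2q)$, then $q\ge c|I|^{-1/a^2}$ by \eqref{eq:dio}. So \eqref{eq:wander} gives $|\phi(I)|\le Cq^{-1/a}\le C|I|^{1/B}$.

If instead $q$ is the least denominator with $|I|\ge10/q$, then $q\le C|I|^{-a^2}$. There are $0<m,n<q$ such that $I_q-m\omega$ and $I_q+n\omega$ lie in $I$ modulo $1$. Then $g^{-m}J_q$ and $g^nJ_q$ lie in $\phi(I)$ modulo $P$. Lemma~\ref{lem:neck}(a) gives $|\phi(I)|>q^{-a}\ge c|I|^B$.
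\end{proof}

\begin{corollary}\label{cor:flat}
If $h_0'$ is not H\"older continuous of any positive exponent, then almost surely $h\notin\cF_\delta$.
\end{corollary}

\begin{proof}
Suppose $g\in\cG_\delta(h)$. By \eqref{eq:holder}, both $g$ and $g^{-1}$ are H\"older continuous. Equations \eqref{eq:s} and \eqref{eq:g} express $2h'(\theta)$ as a Lipschitz function of $(g^{-1}\theta,\theta,g\theta)$. So $h'$ is H\"older continuous. Since $h-h_0\in C^2$, so is $h_0'$.
\end{proof}

\section{The absence of invariant graphs below $C^{7/2}$}\label{sec:positive}

Throughout this section we assume in addition that $h_0\in C^{2+\alpha}$ for some $0<\alpha<1$, and that $3<\gamma<7/2$.

\begin{theorem}\label{thm:positive}
Almost surely $h\notin\cF_\delta$.
\end{theorem}

The following heuristic explains the exponent; it is not used in the proof. Suppose that $\phi$ is smooth and $q'\approx q$. An orbit of length $q$ can be closed up by about $q$ jumps of size $q^{-2}$, at a cost $q^{-3}$ in action. One bump of width $1/q$ changes the action by $q^{-\gamma}$, but $q$ independent bumps change it by $q^{1/2-\gamma}$. This beats $q^{-3}$ when $\gamma<7/2$.

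There are two obstacles. The bumps to be used depend on the orbits, hence on the outcome; this is handled in Section~\ref{sec:growth}. Also $\phi$ may be singular; this is handled in Sections~\ref{sec:twoscale} and~\ref{sec:dimension}.

\subsection{Polynomial growth of the derivative}\label{sec:growth}

\begin{proposition}\label{prop:growth}
There is $B_1=B_1(\alpha,\gamma)$ such that almost surely, for every $g\in\cG_\delta(h)$,
\[
\|DF^n(\theta,g\theta)\|\le Cn^{B_1}\qquad\text{for all }\theta\in\R,\ n\ge1.
\]
\end{proposition}

\begin{proof}
Let $n$ be large, $t\in[0,1)$, and $\theta_i=\phi(t+i\omega)$ for $0\le i\le n+1$. Let $H$ be the Hessian of the action at $\boldsymbol\theta=(\theta_i)$ in the variables $\theta_1,\dots,\theta_n$. It is tridiagonal, and the numbers $\mu_i=-\partial_{12}L(\theta_i,\theta_{i+1})$ lie in $[c,C]$. The matrix $DF^n(\theta_0,\theta_1)$ is the transfer matrix, across the sites $1,\dots,n$, of the Jacobi equation
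\begin{equation}\label{eq:jacobi}
-\mu_{i-1}f_{i-1}+H_{ii}f_i-\mu_if_{i+1}=0.
\end{equation}
Let $N$ be the power of two in $[n^{B^2+1},2n^{B^2+1})$, and put $\sigma=N^{-6}$ and $\rho=\sigma^{1/\alpha}$. By Theorem~\ref{thm:regularity}, the mutual distances of the $\theta_i$ in $\T$ are at least $cn/N$. Call an interval of sites \emph{soft} if the corresponding principal submatrix of $H$ has an eigenvalue less than $\sigma$.

\smallskip
\emph{Step 1: for a suitable $\kappa=\kappa(\alpha)$ and large $n$, there are no $3\kappa+2$ disjoint soft intervals.}
Otherwise, keeping every third one, we get $\kappa$ soft intervals separated by at least two sites from each other and from $0$ and $n+1$. On the $k$-th, choose a vector $f^k$, extended by zero, and a site $i_k$ with
\[
\max_i|f^k_i|=f^k_{i_k}=1,\qquad Hf^k\cdot f^k\le n\sigma.
\]
Put $z^0=\boldsymbol\theta$ and $z^k=\boldsymbol\theta+\rho f^k$, and then round the two common endpoints to $\sigma\rho\Z$. We have $W(\boldsymbol\theta)=0$, the configuration $\boldsymbol\theta$ is critical, and $L\in C^{2+\alpha}$. So Lemma~\ref{lem:W} and Taylor's formula give
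\[
W(z^k)\le n\sigma\rho^2+Cn\rho^{2+\alpha}+C\sigma^2\rho^2\le N\sigma\rho^2.
\]

By \eqref{eq:psi} there is a bump $V_k=\psi_{N,j_k}$ with $|V_k'(\theta_{i_k})|\ge cN$. Among the points of our configurations, only those of index $i_k$ can lie in its support. By \eqref{eq:var}, $m_{kl}=0$ for $l\ne k$, and
\[
|m_{kk}|\ge cN\rho-C\rho-CN^2\rho^2\ge\rho.
\]
Thus $h$ fails a test with $R=\kappa$, $b=\rho$ and $\epsilon=N\sigma\rho^2$. Its weight is $\kappa^{3/2}N^{\gamma-5}\le\kappa^{3/2}N^{-3/2}$. There are at most $N^\kappa$ choices of bumps and $N^{C(\alpha)}$ choices of the class. For $\kappa>2C(\alpha)$, Lemma~\ref{lem:test} and Borel--Cantelli prove Step 1.

\smallskip
\emph{Step 2: the transfer matrix across an interval $[j,k]$ that is not soft is polynomially bounded.}
The solution of \eqref{eq:jacobi} with $f_{j-1}=0$ and $f_j=1$ has
\[
f_{k+1}=\frac{\det H_{[j,k]}}{\mu_j\cdots\mu_k}.
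\]
Up to bounded factors, the nonzero entries of the transfer matrix are quantities of this form for subintervals of $[j,k]$. These are not soft either, so it suffices to bound $f_{k+1}$.

Let $u_i=\phi(t+\tau+i\omega)-\theta_i>0$ with $\tau=N^{-8B/\alpha}$. Both $\boldsymbol\theta$ and $\boldsymbol\theta+u$ are orbits. Hence $u$ solves an equation of the form \eqref{eq:jacobi}, whose coefficients $H'_{ii},\mu'_i$ are the averages of those at $\boldsymbol\theta+su$, $0\le s\le1$. By \eqref{eq:holder} they differ from $H_{ii},\mu_i$ by at most $C\tau^{\alpha/B}\le\sigma/(3n)$. Since $H_{[j,k]}\ge\sigma$, we get $H'_{[j,k]}\ge(1-1/n)H_{[j,k]}$ as quadratic forms. Therefore $0<f_{k+1}\le Cf'_{k+1}$, where $f'$ solves the primed equation with the same initial values. The Wronskian $\mu_i'(u_if'_{i+1}-u_{i+1}f'_i)$ is constant, so
\[
f'_{k+1}=u_{k+1}\sum_{i=j-1}^k\frac{\mu'_{j-1}u_{j-1}}{\mu'_iu_iu_{i+1}}\le Cn\tau^{-2B},
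\]
by \eqref{eq:holder} again. This is at most a fixed power of $n$.

\smallskip
Finally, starting at site $1$, repeatedly cut off the shortest soft initial interval. Each piece is a non-soft (possibly empty) interval followed by one site. By Step 1 there are at most $3\kappa+1$ pieces, and the remainder is not soft. Multiplying the bounds of Step 2 proves the proposition.
\end{proof}

\begin{corollary}\label{cor:grid}
There is $B_2=B_2(\alpha,\gamma)$ such that almost surely the following holds for every $g\in\cG_\delta(h)$, all large $q$ and all $\theta$. Some orbit $(y_i)$ with $(y_0,y_1)\in q^{-B_2}\Z^2$ satisfies $|y_i-g^i\theta|\le q^{-3B-1}$ for $0\le i\le q$.
\end{corollary}

\begin{proof}
The map $F$ is $C^{1+\alpha}$ near the graph of $g$. Start at a grid point nearest to $(\theta,g\theta)$, and let $e_i$ be the distance between the two $F$-orbits at time $i$. As long as these distances are small, variation of constants and Proposition~\ref{prop:growth} give
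\[
e_j\le Cq^{B_1}\Bigl(e_0+\sum_{i<j}e_i^{1+\alpha}\Bigr)\qquad(j\le q).
\]
If $\alpha B_2>(1+\alpha)B_1+1$, induction yields $e_j\le2Cq^{B_1}e_0$ for large $q$. It remains to require also $B_2>B_1+3B+1$.
\end{proof}

\subsection{An inequality between two scales}\label{sec:twoscale}
The concentration of the measure $\mathrm d\phi$ at scale $\tau\in(0,1]$ is measured by
\[
E(\tau)=\frac1\tau\int_0^1\bigl(\phi(t+\tau)-\phi(t)\bigr)^2\dd t
=\int_{[0,1)}\int_\R\Bigl(1-\frac{|t-t'|}\tau\Bigr)_+\dd\phi(t')\dd\phi(t).
\]
This function is continuous and nondecreasing. Minkowski's inequality, the Cauchy--Schwarz inequality and \eqref{eq:holder} give
\begin{equation}\label{eq:E}
E(n\tau)\le nE(\tau)\quad(n=1,2,\dots),\qquad\tau\le E(\tau)\le C\tau^{1/B}.
\end{equation}
We say that $\tau$ is \emph{$\beta$-spread} if $E(\tau/n)\le n^{-\beta}E(\tau)$ for all $n\ge1$.

\begin{proposition}\label{prop:twoscale}
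Let $1/\beta$ be a positive integer. Almost surely, for every $g\in\cG_\delta(h)$, all large consecutive denominators $q<q'$ of $\omega$, and every $\beta$-spread $\tau\in[q^{-3B},1/(4q)]$,
\begin{equation}\label{eq:twoscale}
\tau E(\tau)^{\gamma-1/2}\le q^\beta\,\tau_*E(\tau_*),\qquad\text{where }\tau_*=\frac1{qq'}.
\end{equation}
\end{proposition}

\begin{proof}
Fix an integer $\kappa$ with $\kappa\beta/2>6B_2+4$. Suppose that \eqref{eq:twoscale} is false for some large $q$. We construct a test, of the kind allowed in Lemma~\ref{lem:adaptive}, which $h$ fails.

\smallskip
\emph{Step 1: closing up the orbits.} Let $p/q$ be the convergent, $\Delta=q\omega-p$ and $m=\lfloor q/2\rfloor$. For $t\in\R$ put
\[
z_i(t)=\phi\Bigl(t+i\omega-\Delta\frac{(i-m)_+}{q-m}\Bigr),\qquad0\le i\le q.
\]
For large $q$ this configuration is admissible and belongs to the periodic class $(p,q)$. Up to time $m$ it is a $g$-orbit. Afterwards the argument of $\phi$ is corrected by at most $2\tau_*$ at each step. By Lemma~\ref{lem:W}(c) and \eqref{eq:E},
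\begin{equation}\label{eq:cost}
\int_0^1W(z(t))\dd t\le Cq\,\tau_*E(\tau_*).
\end{equation}
We can also write $z_i(t)=\phi(t+ip/q+o_i)$ with $o_i$ between $0$ and $\Delta/2$. Hence, for any interval $I$ of length $\tau\le1/(4q)$,
\begin{equation}\label{eq:disjoint}
\text{the arcs }z_i(I),\ 0\le i<q,\text{ are pairwise disjoint in }\T.
\end{equation}

\smallskip
\emph{Step 2: scales.} The values of $\phi(t+\tau)-\phi(t)$ below $E(\tau)/(2P)$ contribute at most half of the integral defining $E(\tau)$. The others fall into $O(\log q)$ dyadic ranges. So there is $\ell\in2^\Z$ with
\begin{equation}\label{eq:ell}
cE(\tau)\le\ell\le P,\qquad|G|\,\ell^2\ge\frac{c\,\tau E(\tau)}{\log q},\qquad
G:=\{t\in\R/\Z:\phi(t+\tau)-\phi(t)\ge\ell\}.
\end{equation}
Let $M$ be the power of two in $[\log^2q,2\log^2q)$, and define
\[
M_0=1,\qquad M_k=(M^4M_{k-1})^{1/\beta},\qquad\lambda_k=\frac{\ell}{M^2M_k},\qquad N=\frac M{\lambda_\kappa}.
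\]
The $M_k$, $k\le\kappa$, are powers of two bounded by a fixed power of $\log q$. Also $N$ is a power of two, and $N_0\le N\le q^{3B+1}$ for large $q$.

\smallskip
\emph{Step 3: choice of an interval.} For $t\in[0,1)$ let $I=[t,t+\tau]$, and let $\cD_k$ be the partition of $I$ into $M_k$ equal intervals. Define
\[
S_0=\{0\le i\le m:t+i\omega\in G\},\qquad
Y_0=\sum_{t'}W(z(t')),\qquad
Y_k=\sum_{i=0}^m\sum_{J\in\cD_k}|z_i(J)|^2\quad(1\le k\le\kappa),
\]
where $t'$ runs over the $M_\kappa+1$ endpoints of $\cD_\kappa$. Integrating in $t$, we find
\[
\int|S_0|=(m+1)|G|,\qquad\int Y_0\le CM_\kappa q\,\tau_*E(\tau_*),\qquad\int Y_k=(m+1)\,\tau E(\tau/M_k).
\]
Write $\bar Y_k>0$ for the right-hand sides corresponding to $Y_k$. The function $|S_0|/\!\int|S_0|-\frac1{\kappa+1}\sum_{k=0}^\kappa Y_k/\bar Y_k$ has nonnegative integral, and is nonpositive where $S_0=\emptyset$. So it is nonnegative at some $t$ with $S_0\ne\emptyset$. Fix this $t$. By \eqref{eq:ell} and the spreading hypothesis,
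\begin{equation}\label{eq:Yk}
Y_k\le C\log q\,|S_0|\,\ell^2M_k^{-\beta}\qquad(1\le k\le\kappa).
\end{equation}
The failure of \eqref{eq:twoscale} gives $\tau_*E(\tau_*)/(\tau E(\tau))\le q^{-\beta}E(\tau)^{\gamma-3/2}\le Cq^{-\beta}\ell^{\gamma-3/2}$. Hence
\begin{equation}\label{eq:Y0}
Y_0\le CM_\kappa\log q\;q^{-\beta}\,|S_0|\,\ell^{\gamma+1/2}.
\end{equation}

By Corollary~\ref{cor:grid} there are orbits $y^-,y^+$, issued from the grid $q^{-B_2}\Z^2$, which stay within $1/N$ of $z(t)$ and $z(t+\tau)$ respectively up to time $m$. Put
\[
S=\{0\le i\le m:\ y_i^+-y_i^-\ge\ell/2\}.
\]
Then $S\supset S_0$, and $|z_i(I)|\ge\ell/4$ for $i\in S$. By \eqref{eq:disjoint}, $|S|\le4P/\ell$. So \eqref{eq:Y0} shows that, for every endpoint $t'$ of $\cD_\kappa$, the configuration $z(t')$ is $\epsilon$-minimal with
\begin{equation}\label{eq:eps}
\epsilon:=q^{-2\beta/3}|S|^{1/2}\ell^\gamma.
\end{equation}

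\smallskip
\emph{Step 4: configurations at well separated distances.} Define a measure on $I$ by $\nu(J)=\sum_{i\in S}|z_i(J)|$, so that $\nu(I)\ge|S|\ell/4$. Let $1\le k\le\kappa$. Call $(J,i)\in\cD_k\times S$ \emph{irregular} if $|z_i(J)|>\lambda_{k-1}/2$, or if $z_i(J)$ comes within $\lambda_0$ of an endpoint of $z_i(I)$. By \eqref{eq:Yk}, the sum of $|z_i(J)|$ over the irregular pairs is at most
\[
\frac{2Y_k}{\lambda_{k-1}}+4\lambda_0|S|\le\frac{C\log q}{M^2}\,|S|\ell\le\frac{\nu(I)}M.
\]
Call $J\in\cD_k$ \emph{good} if
\begin{equation}\label{eq:good}
\sum_{i:\ (J,i)\text{ irregular}}|z_i(J)|\le M^{-1/2}\nu(J)\qquad\text{and}\qquad\nu(J)\ge M|S|\lambda_k.
\end{equation}
The other intervals of $\cD_k$ have total measure at most $(M^{-1/2}+4/M)\nu(I)$. For large $q$ there is therefore a chain $J_1\supset\dots\supset J_\kappa$ of good intervals $J_k\in\cD_k$.

Let $t_0$ be the left endpoint of $J_\kappa$, and $z^0=z(t_0)$. For one of the two endpoints $t_k$ of $J_k$, the configuration $z^k=z(t_k)$ and the distances $d_i^k=|z_i^k-z_i^0|$ satisfy $\sum_{i\in S}d^k_i\ge\nu(J_k)/2$. Let $S_k$ be the set of $i\in S$ such that $(J_k,i)$ is not irregular and $d_i^k\ge2\lambda_k$. Since $d_i^k\le|z_i(J_k)|$, \eqref{eq:good} gives
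\begin{equation}\label{eq:typical}
\sum_{i\in S\setminus S_k}d_i^k\le3M^{-1/2}\nu(J_k),\qquad\sum_{i\in S_k}d_i^k\ge\tfrac14\nu(J_k).
\end{equation}

\smallskip
\emph{Step 5: the test.} Let $y$ be an orbit issued from the grid which stays within $1/N$ of $z^0$ up to time $m$. For $1\le l\le\kappa$, $i\in S$ and each integer $j$ such that
\[
y_i^-+\frac{\lambda_0}2\le\frac{jP}N\le y_i^+-\frac{\lambda_0}2\qquad\text{and}\qquad\lambda_l<\Bigl|\frac{jP}N-y_i\Bigr|\le\lambda_{l-1},
\]
put $v_{l,j}=|jP/N-y_i|/\lambda_0$, with $j$ read modulo $N$. Let all other $v_{l,j}$ be zero.

Recall that $1/N=\lambda_\kappa/M$. So a bump attached to $i$ is supported in $z_i(I)$, at distance at least $\lambda_0/4$ from the ends of this arc and at least $\lambda_\kappa/2$ from $y_i$ and $z_i^0$. Together with \eqref{eq:disjoint}, this has the following consequences.
\begin{itemize}
\item The $v_l$ are well defined and have disjoint supports, each with at most $R:=|S|N\lambda_0=|S|MM_\kappa$ elements.
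\item No used bump has in its support a point $y^-_i$, $y_i$ or $y^+_i$ with $0\le i\le m$.
\item For $0\le i<q$ we have $V_l(z^k_i)=0$ whenever $k=0$ or $i\notin S$.
\end{itemize}
Moreover, by \eqref{eq:psi}, $\sum_lV_l(z_i^k)\le2d_i^k/\lambda_0$ for all $i\in S$. If $i\in S_k$, then $2\lambda_k\le d_i^k\le\lambda_{k-1}/2$, and $z_i^k$ is at distance at least $\lambda_0$ from the ends of $z_i(I)$. Then every bump that is nonzero at $z_i^k$ occurs in $V_k$, so
\[
V_k(z_i^k)\ge d_i^k/(2\lambda_0),\qquad V_l(z_i^k)=0\quad(l\ne k).
\]
By \eqref{eq:var}, \eqref{eq:typical} and \eqref{eq:good}, for large $q$,
\[
|m_{kk}|-\sum_{l\ne k}|m_{kl}|\ge\bigl(c-CM^{-1/2}\bigr)\frac{\nu(J_k)}{\lambda_0}\ge\frac{|S|}{M_\kappa}=:b.
\]
Thus $h$ fails the test given by the periodic class $(p,q)$, the $V_l$, and $R,b,\epsilon$. By \eqref{eq:eps} its weight is
\[
(M^3M_\kappa)^\gamma\,(MM_\kappa)^{3/2}\,M_\kappa^2\;q^{-2\beta/3}\le q^{-\beta/2}.
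\]

\smallskip
\emph{Step 6: the union bound.} Fix $q,p,\ell$ and the three initial pairs. The formulas for $S$, $v_l$, $R$, $b$ and $\epsilon$ then involve only the three orbit segments $y^-,y,y^+$. They define a rule as in Lemma~\ref{lem:adaptive}, if we assign nothing whenever they do not produce a test of the kind required there.

For given $q$ there are at most $q$ values of $p$, and $O(\log q)$ values of $\ell\in[q^{-3B-1},P]$. The initial pairs lie in a fixed bounded set, so there are $O(q^{6B_2})$ choices for them. The probability that one of these tests is failed is therefore $O(q^{6B_2+2-\kappa\beta/2})=O(q^{-2})$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}}\label{sec:dimension}
Take an outcome for which Theorem~\ref{thm:regularity} holds and Proposition~\ref{prop:twoscale} holds for every $\beta$. Suppose that $g\in\cG_\delta(h)$. By \eqref{eq:E}, the lower correlation dimension
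\[
D=\liminf_{\tau\to0}\frac{\log E(\tau)}{\log\tau}
\]
lies in $[1/B,1]$.

Let $\beta\le1/(4B)$, and let $q<q'$ be large consecutive denominators. Then $E(\tau)\le\tau^{D-\beta}$ for all $\tau\le1/q$. So $E(\tau)\tau^{-\beta}$ attains its maximum on $(0,1/(4q)]$ at some $\tau$. This $\tau$ is $\beta$-spread, and
\[
\tau^{D-\beta}\ge E(\tau)\ge\tau^\beta E\bigl(1/(4q)\bigr)\ge\tfrac14\tau^\beta E(1/q).
\]
In particular $\tau\ge(E(1/q)/4)^{1/(D-2\beta)}\ge q^{-3B}$. Inserting these bounds in \eqref{eq:twoscale}, and using $\gamma-\frac12<3$, we get
\[
c\,E(1/q)^{\gamma-\frac12+\frac{1+3\beta}{D-2\beta}}\le(qq')^{-(1+D-2\beta)}.
\]
Since $\gamma-\frac12<3$, a small enough $\beta$ yields a number $\lambda$ such that, for all large consecutive denominators,
\begin{equation}\label{eq:lambda}
E(1/q)\le(qq')^{-\lambda},\qquad\lambda>\lambda_*:=\frac{1+D}{3+1/D}.
\end{equation}
Recall that $1/q\le E(1/q)$. So \eqref{eq:lambda} forces $\lambda\le1/2$. It also gives the first inequality below, and applied to the next pair of denominators it gives the second:
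\[
E(1/q)\le q'^{-\lambda/(1-\lambda)},\qquad E(1/q')\le q'^{-2\lambda}.
\]

Now let $\tau$ be any small number, and choose $q,q'$ with $1/q'\le\tau\le1/q$. The first inequality gives $q'\le E(\tau)^{-(1-\lambda)/\lambda}$. The second one and \eqref{eq:E} give
\[
E(\tau)\le2\tau q'E(1/q')\le2\tau q'^{\,1-2\lambda}\le2\tau E(\tau)^{-\Phi(\lambda)},\qquad\Phi(\lambda):=\frac{(1-2\lambda)(1-\lambda)}\lambda.
\]
Hence $D\ge1/(1+\Phi(\lambda))$, that is, $\Phi(\lambda)\ge(1-D)/D$. But $\Phi$ is strictly decreasing on $(0,1/2]$, so
\[
\Phi(\lambda)<\Phi(\lambda_*)=\frac{1-D}D\Bigl(1-\frac{2D^3}{(1+D)(1+3D)}\Bigr)\le\frac{1-D}D.
\]
This contradiction proves the theorem.\qed

\section{Escaping orbits: proof of the Main Theorem}\label{sec:escape}

\subsection{Le Calvez's theorems}
Let $\A=(\R/2\pi\Z)\times[0,\pi]$, with lower and upper boundary circles $C_0$ and $C_1$. A \emph{topological twist} is a homeomorphism $f$ of $\A$, isotopic to the identity, with the following property: along each vertical segment, the lifted first coordinate of $f$ is strictly increasing and that of $f^{-1}$ is strictly decreasing. It is \emph{non-wandering} if every nonempty open set meets one of its positive iterates.

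\begin{theorem}[{Le Calvez \cite[Theorems 5 and 6]{LC23}}]\label{thm:LC}
Let $f$ be a non-wandering topological twist.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $U$ be an invariant open set that contains $C_1$, is disjoint from $C_0$, and is homeomorphic to a half-open annulus. Then its frontier is the graph of a continuous function.
\item If $C_0$ and $C_1$ are the only invariant graphs of continuous functions, then some orbit in the interior of $\A$ tends to $C_0$ in the past and to $C_1$ in the future.
\end{enumerate}
\end{theorem}

Le Calvez states these results for maps that are monotone with respect to the vertical foliation. Topological twists have this property by the proof of \cite[Proposition 4]{LC23}, as observed in \cite[Section 5.2]{Sor26}.

\subsection{Tables without invariant graphs}
For centrally symmetric tables the next statement is proved in \cite[Section 5]{Sor26}. We go through the argument to check that symmetry is not needed.

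\begin{proposition}\label{prop:escape}
If $h\in\cH^1$ has no invariant graph, then $|T^nx|\to\infty$ for some $x$.
\end{proposition}

\begin{proof}
Suppose first that some nonempty open subset of $\R^2\setminus K$ is disjoint from all its positive iterates. These iterates are then pairwise disjoint. Since $T$ preserves area, almost every point of the set visits each disk finitely often, and so escapes. We may thus assume that there is no such set.

Use the coordinates $(\theta,d)$, where $d=\eta-\theta$. By \eqref{eq:F} and the limits stated after \eqref{eq:s}, $T$ extends to a homeomorphism $f$ of $\A$. It is the identity on $C_0$, and the rotation by $\pi$ on the circle at infinity $C_1$. Hence it is isotopic to the identity. By \eqref{eq:twist} it is a topological twist, and it is non-wandering by assumption.

Let $\Gamma\subset\A$ be an invariant graph of a continuous function. By hypothesis it meets $C_0$ or $C_1$. The map $f$ preserves the cyclic order on $\Gamma$. So the sums $d_0+\dots+d_{n-1}$ along two orbits in $\Gamma$ differ by at most $2\pi$.

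If $\Gamma$ meets $C_1$, it follows that $\sum_n(\pi-d_n)<\infty$ along every orbit in $\Gamma$. This is false on $C_0$. It is also false in the interior of $\A$. There $|Tx|\le|x|+C$, so $s^+$ grows at most linearly along an orbit, while $s^+\sin d\ge c$ for $d$ near $\pi$; thus $\pi-d_n\ge c/(n+1)$. Therefore $\Gamma=C_1$.

If $\Gamma$ meets $C_0$, then $d_0+d_1+d_2\le2\pi$ on $\Gamma$. This sum equals $3\pi$ on $C_1$, so $\Gamma$ avoids a fixed neighbourhood of $C_1$.

The closed region below each $\Gamma\ne C_1$ is invariant. The closure of the union of these regions is an invariant set $\{d\le u(\theta)\}$, where $u$ is upper semicontinuous and $0\le u\le\max u<\pi$. Its complement $U$ is a half-open annulus: write $u$ as the limit of a strictly decreasing sequence of continuous functions, and straighten their graphs along the verticals. The frontier of $U$ contains the graph of $u$. By Theorem~\ref{thm:LC}(a), $u$ is continuous and its graph is invariant.

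Identify $\{d\ge u(\theta)\}$ with $\A$ by a map that is affine on verticals. The restriction of $f$ becomes a non-wandering topological twist whose only invariant graphs are the boundary circles. Theorem~\ref{thm:LC}(b) gives an interior orbit tending to $C_1$, that is, an escaping orbit of $T$.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $\cR=\cX\setminus\bigcup_{n\ge1}\cF_{1/n}$. By Lemma~\ref{lem:closed}, $\cR$ is a $G_\delta$ subset of $\cX$ and its elements satisfy (i). By Proposition~\ref{prop:escape} they satisfy (ii). It remains to prove density.

\smallskip
\emph{Case \textup{(A)}.} Let $2<r<7/2$ and $h_0\in\cH^r$. Choose $\gamma$ with $\max(3,r)<\gamma<7/2$. By Theorem~\ref{thm:positive}, applied with every $\delta=1/n$, the random table \eqref{eq:random} lies in $\cR$ almost surely. By \eqref{eq:small}, it is as $C^r$-close to $h_0$ as we wish if $N_0$ is large. If $r=1$ or $r=2$, mollifying and adding a small positive constant shows that $\cH^3$ is dense in $\cH^r$. The claim then follows from the case $r=3$.

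\smallskip
\emph{Case \textup{(B)}.} The space $\cX$ is an open subset of a Fr\'echet space, up to translation. By Baire's theorem it suffices to show that each open set $\cX\setminus\cF_\delta$ is dense.

Let $h_0\in\cX$. Its curvature is bounded, so it satisfies the hypothesis of Section~\ref{sec:model}. Along an arc of length $s$ issued from the infinitely flat point, the normal angle changes by $O(s^n)$ for every $n$, while the contact point moves by about $s$. So $\bp=h_0\bn+h_0'\bt$ is not H\"older continuous, and neither is $h_0'$.

Let $\gamma>3$ be arbitrary. By Corollary~\ref{cor:flat}, some outcome of \eqref{eq:random} lies outside $\cF_\delta$. Since $\cF_\delta$ is $C^1$-closed, so does a finite partial sum of the series. This table differs from $h_0$ by a $C^\infty$ function, whose $C^{\gamma-1}$ norm is as small as we wish if $N_0$ is large. In particular it lies in $\cX$. As $\gamma$ is arbitrary, $\cX\setminus\cF_\delta$ is dense.\qed

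\appendix

\section{Proofs of the lemmas of Section~\ref{sec:prelim}}\label{app}

\subsection{Proof of Lemma~\ref{lem:closed}}
Given an invariant graph, define $g$ by $s^+(\theta,g\theta)=s(\theta)$. Then $g$ lifts the circle homeomorphism induced by $T$, and it is increasing because $g-\id$ is bounded. Invariance means $s^-(\theta,g\theta)=s(g\theta)$, which is \eqref{eq:g}. Conversely, a solution of \eqref{eq:g} defines an invariant graph. This proves the first claim for $P=2\pi$.

If $P=\pi$, then $\hat g(\theta)=g(\theta+\pi)-\pi$ also solves \eqref{eq:g}. The homeomorphism $\max(g,\hat g)$ commutes with translation by $\pi$ and has inverse $\min(g^{-1},\hat g^{-1})$. By \eqref{eq:twist} it solves \eqref{eq:g} too.

Now let $h_n\to h$ in $\cH^1$ and $g_n\in\cG_\delta(h_n)$. We claim that the $g_n^{\pm1}$ are equicontinuous. Let $\theta_n\le\theta_n'$ both tend to $\theta$. Along a subsequence, $g_n\theta_n$ and $g_n\theta_n'$ have limits $\eta\le\eta'$, and $g_n^{-1}\theta_n$ and $g_n^{-1}\theta_n'$ have limits $\zeta\le\zeta'$. Passing to the limit in \eqref{eq:g} and using \eqref{eq:twist},
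\[
s^+(\theta,\eta)\le s^+(\theta,\eta')=s^-(\zeta',\theta)\le s^-(\zeta,\theta)=s^+(\theta,\eta).
\]
So $\eta=\eta'$ and $\zeta=\zeta'$, which proves the claim. By the Arzel\`a--Ascoli theorem, a subsequence of $(g_n)$ converges to an element of $\cG_\delta(h)$.\qed

\subsection{Proof of Lemma~\ref{lem:W}}
Let $s(\theta)$ be the common value in \eqref{eq:g}, and let $Q$ be a primitive of $\frac12(s^2+h^2-h'^2)$. Put $W(\theta,\eta)=L(\theta,\eta)+Q(\theta)-Q(\eta)-c_1$. Since $Q'$ is $P$-periodic, $A_h-W$ is constant on each class. By \eqref{eq:dL},
\[
2\partial_1W=s^+(\theta,g\theta)^2-s^+(\theta,\eta)^2,\qquad
2\partial_2W=s^-(\theta,\eta)^2-s^-(g^{-1}\eta,\eta)^2.
\]
Both derivatives vanish on the graph of $g$, which is rectifiable. So we can choose $c_1$ such that $W$ vanishes there. By \eqref{eq:twist}, $\partial_2W$ has the sign of $g^{-1}\eta-\theta$ and modulus at most $C|g^{-1}\eta-\theta|$. Integrating from $g\theta$ to $\eta$ proves (a), and (b) follows.

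If $h\in C^2$, then $s^\pm$ are $C^1$. For $0<\theta'-\theta\le\delta$, \eqref{eq:twist} gives
\begin{align*}
s(\theta')&\ge s^+(\theta',g\theta)\ge s(\theta)-C(\theta'-\theta),\\
s(\theta')&=s^-(g^{-1}\theta',\theta')\le s(\theta)+C(\theta'-\theta)-c\,(g^{-1}\theta'-g^{-1}\theta).
\end{align*}
So $g^{-1}$ is Lipschitz, and (c) follows from (a).\qed

\begin{thebibliography}{Wan14}

\bibitem[BC08]{BC08} P.~Bernard and G.~Contreras, \emph{A generic property of families of Lagrangian systems}, Ann. of Math. \textbf{167} (2008).

\bibitem[Boy96]{Boy96} P.~Boyland, \emph{Dual billiards, twist maps and impact oscillators}, Nonlinearity \textbf{9} (1996), 1411--1438.

\bibitem[DF09]{DF09} D.~Dolgopyat and B.~Fayad, \emph{Unbounded orbits for semicircular outer billiard}, Ann. Henri Poincar\'e \textbf{10} (2009).

\bibitem[Dou82]{Dou82} R.~Douady, Th\`ese de troisi\`eme cycle, Universit\'e Paris 7, 1982.

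\bibitem[For94]{For94} G.~Forni, \emph{Analytic destruction of invariant circles}, Ergodic Theory Dynam. Systems \textbf{14} (1994).

\bibitem[Her83]{Her83} M.~R.~Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, Vol.~1, Ast\'erisque \textbf{103--104} (1983).

\bibitem[KH07]{KH07} V.~Kaloshin and B.~Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. \textbf{165} (2007).

\bibitem[Kle59]{Kle59} V.~Klee, \emph{Some new results on smoothness and rotundity in normed linear spaces}, Math. Ann. \textbf{139} (1959).

\bibitem[LC23]{LC23} P.~Le~Calvez, \emph{Twist maps of the annulus: an abstract point of view}, Regul. Chaotic Dyn. \textbf{28} (2023).

\bibitem[Mat82]{Mat82} J.~N.~Mather, \emph{Glancing billiards}, Ergodic Theory Dynam. Systems \textbf{2} (1982).

\bibitem[Mat88]{Mat88} J.~N.~Mather, \emph{Destruction of invariant circles}, Ergodic Theory Dynam. Systems \textbf{8}$^*$ (1988).

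\bibitem[Mat91]{Mat91} J.~N.~Mather, \emph{Variational construction of orbits of twist diffeomorphisms}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Mos73]{Mos73} J.~Moser, \emph{Stable and random motions in dynamical systems}, Ann. of Math. Studies 77, Princeton University Press, 1973.

\bibitem[Mos78]{Mos78} J.~Moser, \emph{Is the solar system stable?}, Math. Intelligencer \textbf{1} (1978).

\bibitem[Neu59]{Neu59} B.~H.~Neumann, \emph{Sharing ham and eggs}, Iota, Manchester University, 1959.

\bibitem[Sch07]{Sch07} R.~E.~Schwartz, \emph{Unbounded orbits for outer billiards I}, J. Mod. Dyn. \textbf{1} (2007).

\bibitem[Sor26]{Sor26} A.~Sorrentino, \emph{Unbounded orbits in $C^1$-generic centrally symmetric strictly convex outer billiards}, arXiv:2610.06418.

\bibitem[Wan14]{Wan14} L.~Wang, \emph{Total destruction of Lagrangian tori}, arXiv:1403.0987.

\end{thebibliography}

\end{document}
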